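\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E_s}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ma}{\mathcal M_{\rm aff}}
\newcommand{\Ms}{\mathcal M_{\rm Sob}}
\newcommand{\SL}{\operatorname{SL}(n)}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{\bf\Large The Sharp Affine Sobolev Inequality of Higher Order\\ and its Stability in High Dimensions
\footnotetext{2020 \emph{Mathematics Subject Classification}. Primary 46E35; Secondary 26D10, 52A40.
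\endgraf \emph{Key words and phrases.} Affine Sobolev inequality, higher order, sharp constant, stability, log-concave measures.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad
For every order $s>1$ and all but finitely many dimensions $n$, we find the best constant and all optimizers of the affine Sobolev inequality on $\dot H^s(\R^n)$. We also prove two-sided stability estimates for the inequality and for its low-energy critical points. In place of symmetrization, the proof uses a classification of local minimizers. This rests on a second variation identity and on the logarithmic bound for the Poincar\'e constant of log-concave measures.}
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction and main results}

The affine Sobolev inequalities of Zhang \cite{z99} and of Lutwak, Yang and Zhang \cite{lyz02} imply the sharp Euclidean ones and are invariant under all volume preserving linear maps. Their optimal stability theory has recently been developed by Frank, Li and Yang \cite{fly26} and by Fan, Li and Zhang \cite{flz26b,flz26c}. These results, and their fractional counterparts \cite{hl24,flz26}, involve at most one derivative. In this paper we consider more than one derivative, where the sharp inequality itself has to be proved first.

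Throughout,
\[
n\ge3,\qquad 1<s<\frac n2,\qquad p:=2s,\qquad q:=\frac{2n}{n-p}.
\]
Thus $p$ is the order of an operator and not an integrability exponent. Let $\dot H^s$ be the space of real functions $u\in L^q(\R^n)$ with $\|u\|^2:=\int_{\R^n}|k|^p|\widehat u(k)|^2\,dk<\infty$, where $\widehat u$ is the unitary Fourier transform. The energy of $u$ in the direction $\xi\in\R^n$ is
\[
a_u(\xi):=\int_{\R^n}|\xi\cdot k|^p\,|\widehat u(k)|^2\,dk .
\]
It equals $\|\nabla_\xi^su\|_2^2$ if $s$ is an integer. Write $d\theta$ for the uniform probability measure on $\Sp$ and put $\kappa:=\int_{\Sp}|\theta_1|^p\,d\theta$. The \emph{affine Sobolev energy of order $s$} is given by $\cE(0):=0$ and
\[
\cE(u)^2:=\frac1\kappa\left[\int_{\Sp}a_u(\theta)^{-\frac np}\,d\theta\right]^{-\frac pn}.
\]
It is invariant under $\SL$. By Jensen's inequality $\cE(u)\le\|u\|$, with equality for radial $u$. Lieb's sharp Sobolev inequality \cite{l83} reads
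\begin{equation}\label{eq-lieb}
\|u\|^2\ge S\|u\|_q^2,\qquad S:=\frac{\Gamma(\frac n2+s)}{\Gamma(\frac n2-s)}\,|\mathbb S^n|^{\frac{2s}n}.
\end{equation}
We denote by $\Ms$ the set of functions for which equality holds in \eqref{eq-lieb}, and set $\Ma:=\{v\circ T: v\in\Ms,\ T\in\SL\}$.

Our first result is that $\|u\|$ can be replaced by $\cE(u)$ without changing the constant.

\begin{theorem}\label{thm-main}
There are a nondecreasing function $n_0:(1,\infty)\to\mathbb N$ and a number $s_0>1$ with the following property. Assume that one of these conditions holds:
\begin{equation}\label{eq-range}
{\rm(a)}\ \ n\ge n_0(s);\qquad{\rm(b)}\ \ s\le s_0;\qquad{\rm(c)}\ \ q\text{ is an even integer}.
\end{equation}
Then, for every $u\in\dot H^s$,
\begin{equation}\label{eq-main}
\cE(u)^2\ge S\|u\|_q^2,
\end{equation}
and equality holds if and only if $u\in\Ma$.
\end{theorem}

\begin{remark}
\begin{enumerate}[{\rm(i)}]
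\item For $s=2$ the theorem says that
\[
\left[\int_{\Sp}\|\nabla^2_\theta u\|_2^{-\frac n2}\,d\theta\right]^{-\frac4n}\ge\frac{3S}{n(n+2)}\,\|u\|_{\frac{2n}{n-4}}^2
\]
for $n\in\{5,6,8\}$ and for all large $n$.
\item To the best of our knowledge, the optimal constant in \eqref{eq-main} was not previously known for any $s>1$. The substance of the theorem is case (a). Case (b) comes from the same method, and case (c) is a short consequence of classical rearrangement inequalities.
\item We expect \eqref{eq-main} to hold for all $1<s<n/2$, but we do not prove this. For each $s$, finitely many dimensions may remain open, and our $n_0(s)$ is large and not made explicit. In all dimensions,  Proposition \ref{prop-local} shows that the nonzero elements of $\Ma$ are nondegenerate local minimizers, and Lemma \ref{lem-compact} shows that the optimal constant is attained.
\end{enumerate}
\end{remark}

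The second result determines the size of the deficit in \eqref{eq-main}. Put
\[
d(u):=\inf_{T\in\SL,\ v\in\Ms}\|u\circ T-v\|.
\]

\begin{theorem}\label{thm-stab}
Under the assumption of Theorem \ref{thm-main}, there is a constant $c_{n,s}>0$ such that, for every $u\in\dot H^s$,
\begin{equation}\label{eq-stab}
c_{n,s}\,d(u)^2\le\cE(u)^2-S\|u\|_q^2\le d(u)^2 .
\end{equation}
\end{theorem}

The third result concerns the Euler--Lagrange equation. To $u\ne0$ we attach the symbol
\begin{equation}\label{eq-symbol}
m_u(k):=\frac1\kappa\int_{\Sp}|\theta\cdot k|^pf_u(\theta)\,d\theta,
\qquad
f_u:=\left[\int_{\Sp}a_u^{-\frac np}\,d\theta\right]^{-1-\frac pn}a_u^{-1-\frac np}.
\end{equation}
For any symbol $m$ we write $\|v\|_m^2:=\int_{\R^n}m|\widehat v|^2$. Critical points of
\[
\cR(u):=\cE(u)^2/\|u\|_q^2
\]
with $\|u\|_q=1$ solve $m_u(D)u=\cE(u)^2|u|^{q-2}u$. An affine invariant measure of the error in this equation is
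\[
\delta_{\rm aff}(u):=\sup_{\|\varphi\|_{m_u}\le1}\left|\left\langle m_u(D)u-\cE(u)^2|u|^{q-2}u,\varphi\right\rangle\right|.
\]

\begin{theorem}\label{thm-crit}
Under the assumption of Theorem \ref{thm-main}, there are positive constants $\varepsilon,c,C$, depending only on $n$ and $s$, such that every $u\in\dot H^s$ with $\|u\|_q=1$ and $\cE(u)^2\le S+\varepsilon$ satisfies
\[
c\,d(u)\le\delta_{\rm aff}(u)\le C\,d(u).
\]
\end{theorem}

\begin{remark}
\begin{enumerate}[{\rm(i)}]
\item The exponents in Theorems \ref{thm-stab} and \ref{thm-crit} are optimal; see Section \ref{sec-sharp}.
\item The energy window in Theorem \ref{thm-crit} is narrower than the one available at first order in \cite[Theorem 1.2]{fly26}. The reason is that we classify local minimizers, whereas \cite[Theorem 2.1]{fly26} classifies all positive finite energy solutions.
\end{enumerate}
\end{remark}

\subsection{Background}

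\subsubsection*{Affine Sobolev inequalities of order at most one}

The first order inequalities of \cite{z99,lyz02} combine a rearrangement of level sets with the Petty projection inequality or its $L_p$ version. Haddad, Jim\'enez and Montenegro \cite{hjm16,hjm21} showed how to read the affine energy as an anisotropic energy whose norm depends on the function. Formula \eqref{eq-symbol} is the higher order form of their idea. For $0<s<1$, inequality \eqref{eq-main} is due to Haddad and Ludwig \cite{hl24}, whose proof uses the Riesz rearrangement inequality.

\subsubsection*{Higher order}

Bullion-Gauthier \cite{bg25} established affine Sobolev inequalities of every order, including \eqref{eq-main} with a non-optimal constant. The usual routes to the optimal constant are closed when $s>1$. Rearrangement does not decrease the energy. Moreover, Lieb's passage to the dual inequality relies on the positivity of the Riesz kernel, and there is no reason for the fundamental solution of $m_u(D)$ to be positive.

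Frank and Lieb \cite{fl12} gave a proof of \eqref{eq-lieb} without rearrangement. It combines the second variation with Hersch's center of mass normalization \cite{h70} and concludes with spherical harmonics. We borrow the first two ingredients. The last one is unavailable, because $m_u(D)$ is neither rotation invariant nor conformally covariant.

\subsubsection*{Stability}

The stability of \eqref{eq-lieb} was proved by Bianchi and Egnell \cite{be91} for $s=1$ and by Chen, Frank and Weth \cite{cfw13} for all $s$. In the affine case, see \cite{fly26,flz26b,flz26c} for first order and \cite{flz26} for $0<s<1$. We follow these works in combining compactness with a local expansion, in which the affine energy produces a variance term.

\subsection{Organization of this paper}

\subsubsection*{Outline of the proof of Theorem \ref{thm-main}}

Section \ref{sec-class} contains the main argument. A local minimizer $u$ of $\cR$ is also a local minimizer of the Sobolev quotient with the fixed symbol $m=m_u$. Lemma \ref{lem-id} turns the second variation of this quotient into an inequality for a vector field $F_m$ that vanishes when $m$ is Euclidean. This inequality says that a certain norm of $F_m$ is at least $1-O(1/n)$ times a nonnegative quantity $Q$.

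On the other hand, $m_u$ is a moment of the log-concave density proportional to $e^{-a_u}$. In isotropic position, we use this to bound the same norm by $(1-\gamma)Q$, where $\gamma$ is a negative power of $\log n$ (Proposition \ref{prop-gap}). For large $n$ the two bounds force $Q=0$, and then $u$ is a bubble. Minimizers exist by Section \ref{sec-compact}, so Theorem \ref{thm-main} follows in cases (a) and (b).

\subsubsection*{Outline of the proofs of Theorems \ref{thm-stab} and \ref{thm-crit}}

In Section \ref{sec-expan} we show that, near a bubble and after an affine normalization, the variance term takes away only a fixed fraction of the Euclidean deficit. Section \ref{sec-proof} combines this with compactness and completes all proofs.

\subsection{Explicit parametrization}

Let $\omega(x):=(1+|x|^2)^{-1}$ and $U:=\omega^{(n-p)/2}$. By \cite{l83},
\begin{align*}
\Ms&=\{cU(\lambda(\cdot-x_0)):\ c\in\R,\ \lambda>0,\ x_0\in\R^n\},\\
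\Ma&=\{cU(B(\cdot-x_0)):\ c\in\R,\ B\in\operatorname{GL}(n),\ x_0\in\R^n\}.
\end{align*}
Translations and the dilations $u\mapsto\lambda^{n/q}u(\lambda\,\cdot)$ leave $a_u$ and $\|u\|_q$ unchanged. For $T\in\SL$ we have $a_{u\circ T}=a_u\circ T$. If $u\neq0$, then $a_u^{1/p}$ is a norm on $\R^n$. Finally, $\int_{\Sp}f_u^{n/(n+p)}d\theta=1$, so H\"older's inequality gives
\begin{equation}\label{eq-freeze}
\cE(v)\le\|v\|_{m_u}\quad\text{for all }v\in\dot H^s,\qquad\text{with equality for }v=u.
\end{equation}

\medskip
\emph{Notation.} The letters $c,C$ denote positive constants that may change from line to line. Expectation and variance are written $\E$ and $\Var$. A random vector is \emph{isotropic} if it is centered and its covariance matrix is the identity $I$.

\section{Classification of local minimizers}\label{sec-class}

\begin{theorem}\label{thm-class}
There are $n_0(\cdot)$ and $s_0>1$ such that, if {\rm(a)} or {\rm(b)} of \eqref{eq-range} holds, then every local minimizer of $\cR$ in $\dot H^s\setminus\{0\}$ belongs to $\Ma$.
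\end{theorem}

\subsection{Two identities}

Let $m\in C^2(\R^n)$ be even, homogeneous of degree $p$, and positive away from the origin. Define
\[
F_m(k):=\Delta m(k)\,k-(n+p-2)\nabla m(k).
\]
This field vanishes for $m=|k|^p$. Let $\phi_j:=2x_j\omega$ for $1\le j\le n$ and $\phi_{n+1}:=2\omega-1$. These are the coordinate functions of the inverse stereographic projection, and $\sum_j\phi_j^2=1$.

\begin{lemma}\label{lem-id}
Let $u\in\dot H^s$ and $w:=\nabla u+(n-p)\,x\,\omega u$. Then $\phi_ju\in\dot H^s$, and the functions $h:=\widehat{\omega u}$ and $r:=-i\widehat w$ belong to $L^2(|k|^{p-2}dk)$. With $A:=\int\Delta m\,|h|^2$,
\begin{equation}\label{eq-id1}
\sum_{j=1}^{n+1}\|\phi_ju\|_m^2=\|u\|_m^2+2A
\end{equation}
and
\begin{align}\label{eq-id2}
p(n-p)\|u\|_m^2-(n-p)^2A
&=\int k\cdot F_m\,|\widehat u|^2-2\re\int\overline{\widehat u}\,F_m\cdot r\notag\\
&\quad+\int\left(\Delta m\,|r|^2-2\,\nabla^2m\,r\cdot\overline r\right).
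\end{align}
\end{lemma}

\begin{proof}
Suppose first that $u$ is a Schwartz function. Then so is $h$, and
\[
\widehat u=h-\Delta h,\qquad r=k\widehat u+(n-p)\nabla h .
\]
The left side of \eqref{eq-id1} equals
\[
\int m\left(4|\nabla h|^2+|h+\Delta h|^2\right)=\int m\,|h-\Delta h|^2+2\int m\,\Delta|h|^2=\|u\|_m^2+2A.
\]

For \eqref{eq-id2}, we put $\widehat u=h-\Delta h$ and integrate by parts to obtain
\[
-2\re\int\overline{\widehat u}\,\nabla m\cdot\nabla h=A+\int\Delta m\,|\nabla h|^2-2\int\nabla^2m\,\nabla h\cdot\nabla\overline h .
\]
Multiply by $(n-p)^2$ and substitute $(n-p)\nabla h=r-k\widehat u$. Euler's identities give $k\cdot\nabla m=pm$ and $\nabla^2m\,k=(p-1)\nabla m$. With $J:=\re\int\overline{\widehat u}\,\nabla m\cdot r$ we find
\begin{align*}
2(n-p)\left(p\|u\|_m^2-J\right)
&=(n-p)^2A+\int\Delta m\,|k|^2|\widehat u|^2-2\re\int\overline{\widehat u}\,\Delta m\,k\cdot r+\int\Delta m\,|r|^2\\
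&\quad-2p(p-1)\|u\|_m^2+4(p-1)J-2\int\nabla^2m\,r\cdot\overline r .
\end{align*}
Since $\Delta m\,|k|^2=k\cdot F_m+p(n+p-2)m$, this rearranges to \eqref{eq-id2}.

For $m=|k|^p$ we have $F_m=0$ and $\Delta m\,I-2\nabla^2m\ge p(n-p)|k|^{p-2}I$. Hence \eqref{eq-id2} for this symbol gives $\int|k|^{p-2}(|h|^2+|r|^2)\le C\|u\|^2$, and then \eqref{eq-id1} gives $\|\phi_ju\|\le C\|u\|$. By homogeneity, all terms in both identities are therefore continuous quadratic forms on $\dot H^s$, for every $m$ as above. The lemma follows by density.
\end{proof}

\subsection{A spectral gap for the symbol}

Let $\sigma$ be a finite positive Borel measure on $\Sp$ that is not supported in a hyperplane through the origin. Put
\[
V(z):=|z|^p,\qquad a(x):=\int_{\Sp}V(x\cdot k)\,d\sigma(k).
\]
Let $X$ be a random vector with density proportional to $e^{-a}$, and set $m(k):=\E\,V(X\cdot k)$. Since $p>2$, the functions $a$ and $m$ are convex and of class $C^2$.

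\begin{proposition}\label{prop-gap}
There are $n_0(\cdot)$ and $s_0>1$ such that, if {\rm(a)} or {\rm(b)} holds, then there exist $0<\vartheta<\gamma<1$ with the following property. Whenever $X$ is isotropic, the quantity $Q:=\int k\cdot F_m\,d\sigma$ is nonnegative, and
\begin{equation}\label{eq-pt}
2\nabla^2m\le\vartheta\,\Delta m\,I,
\end{equation}
\begin{equation}\label{eq-gap}
\int_{\Sp}\frac{|F_m|^2}{\Delta m}\,d\sigma\le(1-\gamma)\,Q .
\end{equation}
\end{proposition}

We use three known facts about an isotropic log-concave vector $X$ with density proportional to $e^{-a}$.
\begin{enumerate}[{\rm(F1)}]
\item For $|k|=1$, the density of $Z_k:=X\cdot k$ is at most $\min\{1,Ce^{-c|z|}\}$, with absolute constants; see, for instance, \cite[Section 5]{lv07}.
\item By Klartag's theorem \cite{k23}, there is an absolute constant $C$ such that $\Lambda:=C\log n\ge1$ satisfies $\Var\varphi(X)\le\Lambda\,\E|\nabla\varphi(X)|^2$ for all locally Lipschitz $\varphi$. Consequently \cite{gm83},
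\[
\mathbb P(|X|>\sqrt n+R)\le Ce^{-cR/\sqrt\Lambda}\qquad\text{for all }R>0 .
\]
\item If $a\in C^2$ and $\nabla^2a>0$, then $\Var\varphi(X)\le\E\big[(\nabla^2a)^{-1}\nabla\varphi\cdot\nabla\varphi\big]$. This is the Brascamp--Lieb inequality \cite[Theorem 4.1]{bl76}, which does not require isotropy.
\end{enumerate}
Fact (F3) alone corresponds to the borderline value $\gamma=0$. The gain comes from being allowed to subtract linear functions, an effect familiar from \cite{cfm04}.

\begin{proof}[Proof of Proposition \ref{prop-gap}]
Fix $p_1>2$ and let $2<p\le p_1$. In Steps 1--5 all constants depend only on $p_1$. Functions of $x$ under the sign $\E$ are evaluated at $X$.

\medskip
\emph{Step 1. Reduction to a weighted variance bound.}
For $G\in C^1$ with $G$ and $\nabla G$ of polynomial growth, integration by parts gives $\E[G\nabla a]=\E\nabla G$. If $G$ is homogeneous of degree $\ell$, it follows from $x\cdot\nabla a=pa$ that $\E[p\,aG]=(n+\ell)\E G$. In particular $p\int m\,d\sigma=n$. As $m\ge1$ on the sphere, $\sigma(\Sp)\le n$.

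Define $\rho(x):=|x|^2\nabla a(x)-p\,a(x)\,x$, so that $\rho(x)\cdot x=0$. We have
\[
\nabla m(k)=\E[V'(Z_k)X],\qquad \Delta m(k)=\E[|X|^2V''(Z_k)].
\]
The two rules above give
\[
\E[V'(Z_k)\rho]=\Delta m\,k+2\nabla m-(n+p)\nabla m=F_m(k).
\]
By isotropy they also give
\[
\E[X\otimes\rho]=\E\left[|X|^2I+2X\otimes X\right]-(n+2)\E[X\otimes X]=0 .
\]
Therefore, for every $t\in\R$,
\begin{equation}\label{eq-F}
F_m(k)=\E[\psi_t(Z_k)\rho],\qquad\text{where}\quad\psi_t(z):=V'(z)-tz .
\end{equation}
Taking $t=0$ and using $\nabla a=\int V'(x\cdot k)\,k\,d\sigma$, we get
\begin{equation}\label{eq-Q}
Q=\E[\nabla a\cdot\rho]=\E\left[|X|^{-2}|\rho|^2\right]\ge0 .
\end{equation}

For $b\in L^2(\sigma)$, with norm $\|b\|_\sigma$, and an odd function $\psi$, put
\[
[b,\psi](x):=\int_{\Sp}b(k)\,\psi(x\cdot k)\,d\sigma(k).
\]
This function is odd, so it has mean zero. Suppose that, for some $t$,
\begin{equation}\label{eq-key}
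\E\left[|X|^2[b,\psi_t]^2\right]\le(1-\gamma)\int b^2\Delta m\,d\sigma\qquad\text{for all }b\in L^2(\sigma).
\end{equation}
Take $b=(F_m)_i/\Delta m$. By \eqref{eq-F} and the Cauchy--Schwarz inequality,
\[
\int\frac{(F_m)_i^2}{\Delta m}\,d\sigma=\E\big[[b,\psi_t]\,\rho_i\big]
\le\left((1-\gamma)\int\frac{(F_m)_i^2}{\Delta m}\,d\sigma\right)^{\frac12}\left(\E\frac{\rho_i^2}{|X|^2}\right)^{\frac12}.
\]
Hence $\int(F_m)_i^2/\Delta m\,d\sigma\le(1-\gamma)\E[\rho_i^2/|X|^2]$. Summing over $i$ and using \eqref{eq-Q} gives \eqref{eq-gap}. It remains to prove \eqref{eq-pt} and \eqref{eq-key}.

\medskip
\emph{Step 2. Two variance bounds.}
Let $M$ be the largest eigenvalue of $\int k\otimes k\,d\sigma$. Let $\psi$ be odd and locally Lipschitz. Then $\nabla[b,\psi]=\int b\,\psi'(x\cdot k)\,k\,d\sigma$ almost everywhere, so that $|\nabla[b,\psi]|^2\le M\int b^2\psi'(x\cdot k)^2d\sigma$. By (F2),
\begin{equation}\label{eq-P}
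\E[b,\psi]^2\le\Lambda M\int b^2\,\E\left[\psi'(Z_k)^2\right]d\sigma .
\end{equation}
Next, $\nabla^2a=\int V''(x\cdot k)\,k\otimes k\,d\sigma$. Thus, for every $v\in\R^n$,
\[
(\nabla[b,\psi]\cdot v)^2\le\left(\int b^2\,\frac{\psi'^2}{V''}(x\cdot k)\,d\sigma\right)\nabla^2a\,v\cdot v .
\]
We apply (F3) to $a+\varepsilon|x|^2$ and let $\varepsilon\to0$. Whenever $\psi'^2/V''$ is bounded by a polynomial, this gives
\begin{equation}\label{eq-BL}
\E[b,\psi]^2\le\int b^2\,\E\left[\frac{\psi'^2}{V''}(Z_k)\right]d\sigma .
\end{equation}
For $\delta>0$ let $\chi_\delta(z):=\max\{-\delta,\min\{z,\delta\}\}$. We note that
\begin{equation}\label{eq-cut}
\E\chi_\delta'(Z_k)^2=\mathbb P(|Z_k|\le\delta)\le2\delta,\qquad V''(z)\ge2\delta^{p-2}\ \text{ for }|z|\ge\delta .
\end{equation}

\medskip
\emph{Step 3. A bound on $M$.}
Let $e$ be a unit eigenvector for $M$ and let $b(k):=k\cdot e$. Then $\|b\|_\sigma^2=M$ and
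\[
M\,x\cdot e=[b,z-\chi_\delta](x)+[b,\chi_\delta](x).
\]
We estimate the first summand by \eqref{eq-BL} and the second by \eqref{eq-P}. Since $\E(X\cdot e)^2=1$, we obtain from \eqref{eq-cut}
\[
M\le(\delta^{2-p}M)^{\frac12}+(2\delta\Lambda)^{\frac12}M .
\]
The choice $\delta=1/(8\Lambda)$ gives
\[
M\le M_0:=4(8\Lambda)^{p-2}.
\]

\medskip
\emph{Step 4. The gap without the weight.}
Put $\mu(k):=\E V''(Z_k)$ and $\|b\|_\mu^2:=\int b^2\mu\,d\sigma$. By (F1) there are constants with $0<c_0\le\mu\le C_0$ on $\Sp$. Now choose
\[
\delta:=\min\left\{\frac16,\frac{c_0}{32\,C_0^2\Lambda M_0}\right\},\qquad t:=\delta^{p-2}.
\]
Then
\begin{equation}\label{eq-t}
t\ge c\,(\log n)^{-(p_1-1)(p_1-2)}.
\end{equation}
Write $\psi_t=\eta-t\chi_\delta$, where $\eta'=V''-t\mathbf 1_{\{|z|>\delta\}}$. For $|z|>\delta$ we have $t^2/V''\le t/2$ by \eqref{eq-cut}. Hence
\[
\E\left[\frac{\eta'^2}{V''}(Z_k)\right]\le\mu(k)-\frac{3t}2\,\mathbb P(|Z_k|>\delta)\le\mu(k)-t\le\left(1-\frac t{C_0}\right)\mu(k).
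\]
Applying \eqref{eq-BL} to $\eta$ and \eqref{eq-P} to $\chi_\delta$, we conclude that
\begin{equation}\label{eq-unw}
\left(\E[b,\psi_t]^2\right)^{\frac12}\le\left(1-\frac t{2C_0}+t\sqrt{\frac{2\delta\Lambda M_0}{c_0}}\right)\|b\|_\mu\le\left(1-\frac t{4C_0}\right)\|b\|_\mu .
\end{equation}

\medskip
\emph{Step 5. Large dimensions.}
By (F2), $\Var|X|^2\le4\Lambda n$. Together with (F1), this shows that on $\Sp$
\begin{equation}\label{eq-lap}
|\Delta m-n\mu|=\left|\operatorname{Cov}\left(|X|^2,V''(Z_k)\right)\right|\le C\sqrt{\Lambda n}.
\end{equation}
Also $\nabla^2m\,e\cdot e=\E[V''(Z_k)(X\cdot e)^2]\le C$ for unit vectors $k$ and $e$. So \eqref{eq-pt} holds for large $n$ with $\vartheta=C/n$.

To insert the weight $|X|^2$ in \eqref{eq-unw}, we use the pointwise bound
\[
|x|^2[b,\psi_t](x)^2\le C\,\sigma(\Sp)\|b\|_\sigma^2(1+|x|)^{2p}\le Cn\|b\|_\mu^2(1+|x|)^{2p}.
\]
By (F1), $\E(1+|X|)^{4p}\le Cn^{2p}$. We split the expectation at $|X|=\sqrt n+n^{1/4}$. On the inner part we use \eqref{eq-unw}, and on the outer part the Cauchy--Schwarz inequality and (F2). This gives
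\[
\E\left[|X|^2[b,\psi_t]^2\right]\le\left\{(\sqrt n+n^{\frac14})^2\left(1-\frac t{4C_0}\right)+Cn^{p+1}e^{-cn^{1/4}/\sqrt\Lambda}\right\}\|b\|_\mu^2 .
\]
For large $n$, by \eqref{eq-lap}, the right side is at most
\[
\left(1-\frac t{4C_0}+Cn^{-\frac14}\right)\int b^2\Delta m\,d\sigma .
\]
In view of \eqref{eq-t}, there is a threshold depending only on $p_1$ such that, for all larger $n$, inequality \eqref{eq-key} holds with $\gamma:=t/(8C_0)$, and $\gamma>\vartheta$. We let $n_0(p_1/2)$ be the least such threshold valid for all $2<p\le p_1$. This proves case (a).

\medskip
\emph{Step 6. Orders close to one.}
Let $s<3/2$. By case (a), only the finitely many dimensions $3\le n<n_0(3/2)$ need attention. By (F1), as $p\to2^+$,
\[
\E|V''(Z_k)-2|^2\to0\qquad\text{and}\qquad\E\,\psi_2(Z_k)^4\to0,
\]
uniformly in $k\in\Sp$ and in the isotropic log-concave vector $X$. The first limit gives $\nabla^2m\to2I$ on $\Sp$. Since $n\ge3$, inequality \eqref{eq-pt} holds with $\vartheta=3/4$ for $p$ near $2$. The second limit gives
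\[
\E\left[|X|^2[b,\psi_2]^2\right]\le\|b\|_\sigma^2\int\E\left[|X|^2\psi_2(Z_k)^2\right]d\sigma=o(1)\|b\|_\sigma^2 .
\]
So \eqref{eq-key} holds with $t=2$ and $\gamma=7/8$ for $p$ near $2$. This proves case (b).
\end{proof}

\subsection{Proof of the classification}

\begin{proof}[Proof of Theorem \ref{thm-class}]
Let $u$ be a local minimizer. We make two normalizations, which affect neither the hypothesis nor the conclusion.

First, we replace $u$ by $c\,u\circ T$, with $c>0$ and $T\in\SL$, so that the vector $X$ with density proportional to $e^{-a_u}$ is isotropic. Second, by Hersch's lemma \cite{h70} (see also \cite{fl12}), every probability density on $\mathbb S^n$ has a conformal image with center of mass zero. Up to an orthogonal map, each conformal map of $\mathbb S^n$ is induced by a translation and a dilation of $\R^n$. These do not change $a_u$, so we may also assume that
\begin{equation}\label{eq-com}
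\int_{\R^n}|u|^q\phi_j=0,\qquad1\le j\le n+1 .
\end{equation}

Let $\sigma$ be the image of $|k|^p|\widehat u|^2dk$ under $k\mapsto k/|k|$. In the notation of Proposition \ref{prop-gap} we then have $a=a_u$. Integration in polar coordinates shows that $m$ is a positive multiple of $m_u$. By \eqref{eq-freeze}, $u$ is a local minimizer of $v\mapsto\|v\|_m^2/\|v\|_q^2$. Its second variation therefore gives
\[
\|v\|_m^2\ge(q-1)\frac{\|u\|_m^2}{\|u\|_q^q}\int|u|^{q-2}v^2\qquad\text{whenever}\quad\int|u|^{q-2}uv=0 .
\]
By \eqref{eq-com} we may take $v=\phi_ju$. Summing over $j$ and using \eqref{eq-id1}, we find
\[
A\ge\frac{q-2}2\|u\|_m^2=\frac p{n-p}\|u\|_m^2 .
\]
Thus the left side of \eqref{eq-id2} is nonpositive. Since $k\cdot F_m$ is homogeneous of degree $p$, the first term on the right side of \eqref{eq-id2} is $Q$. With \eqref{eq-pt} we get
\begin{equation}\label{eq-final}
0\ge Q-2\re\int\overline{\widehat u}\,F_m\cdot r+(1-\vartheta)\int\Delta m\,|r|^2 .
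\end{equation}
The function $|F_m|^2/\Delta m$ is also homogeneous of degree $p$. Completing the square and using \eqref{eq-gap}, we arrive at
\[
0\ge Q-\frac1{1-\vartheta}\int_{\Sp}\frac{|F_m|^2}{\Delta m}\,d\sigma\ge\frac{\gamma-\vartheta}{1-\vartheta}\,Q .
\]
As $Q\ge0$ and $\gamma>\vartheta$, this forces $Q=0$. By \eqref{eq-gap}, $F_m\widehat u=0$ almost everywhere, and then \eqref{eq-final} gives $r=0$. In other words,
\[
\nabla u+(n-p)\,x\,\omega u=U\,\nabla(u/U)=0 .
\]
Hence $u$ is a multiple of $U$.
\end{proof}

\section{Relative compactness}\label{sec-compact}

This section and the next are valid for all $1<s<n/2$. We say that $u\ne0$ is in \emph{minimal position} if $\|u\|\le\|u\circ T\|$ for all $T\in\SL$. Normalizations of this kind also underlie \cite{bg25}. The quantity
\[
\|u\circ T\|^2=\frac1\kappa\int_{\Sp}a_u(T\theta)\,d\theta
\]
tends to infinity as $T\to\infty$, so every $u\ne0$ has an image in minimal position. By John's theorem, there is a $T\in\SL$ with $\max_{\Sp}a_{u\circ T}\le n^{p/2}\min_{\Sp}a_{u\circ T}$. Hence
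\begin{equation}\label{eq-john}
\|u\|^2\le n^{\frac p2}\,\cE(u)^2\qquad\text{for $u$ in minimal position}.
\end{equation}
In particular $S_{\rm aff}:=\inf\cR>0$.

\begin{lemma}\label{lem-compact}
Let the functions $u_j$ be in minimal position, with $\|u_j\|_q=1$ and $\cE(u_j)^2\to S_{\rm aff}$. After translations and dilations, a subsequence converges in $\dot H^s$ to a minimizer of $\cR$ in minimal position.
\end{lemma}

\begin{proof}
By \eqref{eq-john}, the sequence is bounded in $\dot H^s$. The norms $a_{u_j}^{1/p}$ are therefore uniformly Lipschitz, and a subsequence converges uniformly on $\Sp$ to a seminorm. By Fatou's lemma the unit ball of this seminorm has finite volume, so it is a norm. Consequently $m_{u_j}$ converges uniformly on $\Sp$ to a positive symbol $m$. By \eqref{eq-freeze},
\[
\|u_j\|_m^2\to S_{\rm aff},\qquad\|v\|_m^2\ge\cE(v)^2\ge S_{\rm aff}\|v\|_q^2\quad\text{for all }v\in\dot H^s .
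\]
A bounded sequence in $\dot H^s$ that does not tend to zero in $L^q$ has, after translations and dilations, a subsequence with a nonzero weak limit \cite{g98}. So we may assume that $u_j\to u\ne0$ weakly and almost everywhere. The Brezis--Lieb lemma \cite{bl83} now gives
\[
S_{\rm aff}=\|u\|_m^2+\lim_{j\to\infty}\|u_j-u\|_m^2\ge S_{\rm aff}\left(\|u\|_q^2+(1-\|u\|_q^q)^{\frac2q}\right).
\]
Since $q>2$ and $u\ne0$, we must have $\|u\|_q=1$, and then $\|u_j-u\|_m\to0$. Both the value of $\cR$ and the minimal position pass to strong limits.
\end{proof}

\section{Expansion of the affine energy}\label{sec-expan}

Write $\varrho(u):=\inf_{v\in\Ms}\|u-v\|$. We quote the following from \cite{cfw13}. The infimum is attained if $\varrho(u)<\|u\|$. Moreover,
\begin{equation}\label{eq-cfw}
\left(\frac{2p}{n+p+2}+o(1)\right)\varrho(u)^2\le\|u\|^2-S\|u\|_q^2\le\varrho(u)^2,
\end{equation}
where $o(1)\to0$ as $\varrho(u)/\|u\|\to0$, and the upper bound holds for all $u\in\dot H^s$.

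\begin{proposition}\label{prop-local}
Let $1<s<n/2$. There is an $\varepsilon>0$ such that every $u$ in minimal position with $\varrho(u)\le\varepsilon\|u\|$ satisfies
\[
\cE(u)^2-S\|u\|_q^2\ge\frac p{n+p+2}\,\varrho(u)^2 .
\]
\end{proposition}

\begin{proof}
Write $u=v+g$ with $v\in\Ms$ and $\|g\|=\varrho:=\varrho(u)$. We may assume that $\|v\|=1$ and that $v$ is centered at the origin. Then $\widehat v$ is real and radial, and $a_v=\kappa$ on $\Sp$. Uniformly on $\Sp$,
\[
\widetilde a:=\frac{a_u}\kappa=1+2\mathcal T\varphi+O(\varrho^2),
\]
where
\[
\mathcal T\varphi(\theta):=\frac1\kappa\int_{\Sp}|\theta\cdot\eta|^p\varphi(\eta)\,d\eta,\qquad
\varphi(\eta):=|\Sp|\int_0^\infty t^{n+p-1}\,\widehat v(t\eta)\re\widehat g(t\eta)\,dt .
\]
The Cauchy--Schwarz inequality gives $\|\varphi\|_{L^2(d\theta)}\le\varrho$. In particular $\widetilde a=1+O(\varrho)$. The mean of $\widetilde a$ is $\|u\|^2$, so Taylor's formula yields
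\begin{equation}\label{eq-taylor}
\cE(u)^2=\|u\|^2-\frac{n+p}{2p}\Var\widetilde a+O(\varrho^3),
\end{equation}
with the variance taken with respect to $d\theta$.

By the Funk--Hecke formula (see, for instance, \cite[Section 5]{fly26}), $\mathcal T$ annihilates odd spherical harmonics. On those of degree $2j$ it acts as multiplication by a number $\beta_{2j}$ with
\[
|\beta_{2j}|=\prod_{i=0}^{j-1}\frac{|p-2i|}{n+p+2i}.
\]
Each factor is less than one, so $|\beta_{2j}|\le|\beta_4|$ for $j\ge2$.

Let $B$ be symmetric and trace-free. Since $u$ is in minimal position, differentiating $\|u\circ e^{tB}\|^2$ at $t=0$ gives $\int|k|^{p-2}(Bk\cdot k)|\widehat u|^2=0$. By the Funk--Hecke formula again, $\widetilde a$ has no component of degree two. Therefore $\Var\widetilde a\le4\beta_4^2\varrho^2+O(\varrho^3)$. Finally, because $p<n$,
\[
\frac{n+p}{2p}\,4\beta_4^2=\frac{2p}{n+p+2}\cdot\frac{(p-2)^2}{(n+p)(n+p+2)}\le\frac14\cdot\frac{2p}{n+p+2}.
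\]
Inserting this in \eqref{eq-taylor} and using \eqref{eq-cfw} proves the proposition.
\end{proof}

\section{Proofs of Theorems \ref{thm-main}, \ref{thm-stab} and \ref{thm-crit}}\label{sec-proof}

\subsection{Proof of Theorem \ref{thm-main}}

The energies $\cE(u)$ and $\|u\|$ agree on $\Ms$, so $\cR=S$ on $\Ma\setminus\{0\}$. In cases (a) and (b), a minimizer of $\cR$ exists by Lemma \ref{lem-compact}, and all minimizers lie in $\Ma$ by Theorem \ref{thm-class}. This proves the theorem in these cases.

In case (c) we rearrange in Fourier space, in the manner of Lenzmann and Sok \cite{ls21}. We also need the following theorem of Lutwak and Zhang \cite{lz97}. For positive continuous functions $f,g$ on $\Sp$,
\begin{equation}\label{eq-lz}
\int_{\Sp}\int_{\Sp}|\theta\cdot\eta|^pf(\theta)g(\eta)\,d\theta\,d\eta\ge\kappa\,\|f\|_{\frac n{n+p}}\|g\|_{\frac n{n+p}},
\end{equation}
and equality implies that $f(\theta)=c|T\theta|^{-n-p}$ for some $c>0$ and $T\in\SL$.

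Fix $u\ne0$ and put $m:=m_u$ and $L:=\int_{\Sp}m^{-n/p}d\theta$. With $f=f_u$ and $g=m^{-1-n/p}$, inequality \eqref{eq-lz} becomes $L\ge L^{1+p/n}$. Thus $L\le1$.

Let $v\in\dot H^s$ be such that $\widehat v$ is bounded and compactly supported. Let $v^\sharp$ be the function whose Fourier transform is the symmetric decreasing rearrangement of $|\widehat v|$. Since $q$ is even, $\|v\|_q^q$ is a constant multiple of the squared $L^2$ norm of the $\frac q2$-fold convolution of $\widehat v$. The Brascamp--Lieb--Luttinger inequality \cite{bll74} then gives $\|v\|_q\le\|v^\sharp\|_q$. The symmetric increasing rearrangement of $m$ is $L^{-p/n}|k|^p$. By the Hardy--Littlewood inequality and \eqref{eq-lieb},
\[
\|v\|_m^2\ge L^{-\frac pn}\|v^\sharp\|^2\ge L^{-\frac pn}S\|v\|_q^2 .
\]
By density the resulting inequality holds for $v=u$, and \eqref{eq-main} follows.

If equality holds in \eqref{eq-main}, then $L=1$, so equality holds in \eqref{eq-lz}. Then $a_{u\circ T}$ is constant on $\Sp$ for some $T\in\SL$. Hence $\|u\circ T\|=\cE(u)$, and $u\circ T\in\Ms$. \qed

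\subsection{Proof of Theorem \ref{thm-stab}}

The upper bound follows from $\cE(u)\le\|u\circ T\|$ and the upper bound in \eqref{eq-cfw}.

Suppose that the lower bound fails for every constant. Then there are functions $u_j$ in minimal position with $\|u_j\|_q=1$ and
\begin{equation}\label{eq-contra}
\cE(u_j)^2-S<\frac1j\,d(u_j)^2 .
\end{equation}
By \eqref{eq-john}, $d(u_j)^2\le\|u_j\|^2\le n^{p/2}\cE(u_j)^2$. Hence $\cE(u_j)^2\to S$. By Lemma \ref{lem-compact} and Theorem \ref{thm-main}, we may assume that $u_j\to u$ in $\dot H^s$, where $u\in\Ma$ is in minimal position and $\|u\|_q=1$. Some image $u\circ T$ belongs to $\Ms$, so $\|u\|^2\le\|u\circ T\|^2=S$. Thus $u\in\Ms$ and $\varrho(u_j)\to0$. As $d(u_j)\le\varrho(u_j)$, Proposition \ref{prop-local} contradicts \eqref{eq-contra} for large $j$. \qed

\subsection{Proof of Theorem \ref{thm-crit}}

The map $u\mapsto a_u$ is a continuous quadratic map from $\dot H^s$ to $C(\Sp)$, and $q>2$. Hence $\cR$ is of class $C^2$ on $\dot H^s\setminus\{0\}$. By \eqref{eq-freeze}, for $\|u\|_q=1$,
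\[
\cR'(u)=2\left(m_u(D)u-\cE(u)^2|u|^{q-2}u\right).
\]
For $T\in\SL$ we have $\|\varphi\circ T\|_{m_{u\circ T}}=\|\varphi\|_{m_u}$, so $\delta_{\rm aff}$ and $d$ are both invariant under $\SL$.

If $d(u)=0$, then $u$ is a minimizer by \eqref{eq-stab}, and $\delta_{\rm aff}(u)=0$. Otherwise, after replacing $u$ by some $u\circ T$, we can choose $v\in\Ms$ with
\[
\|u-v\|\le2d(u)\le2(\varepsilon/c_{n,s})^{\frac12}.
\]
For small $\varepsilon$ we have $\frac12\le\|v\|_q\le2$, and $\frac12\le m_u\le2$ on $\Sp$. Modulo translations and dilations, the possible functions $v$ form a compact set. Moreover $\cR(v)=S$ and $\cR'(v)=0$. Taylor's formula at $v$ therefore gives, with uniform constants,
\[
\|\cR'(u)\|_{\dot H^{-s}}\le C\|u-v\|,\qquad
\cR'(u)[u-v]=2(\cR(u)-S)+o(\|u-v\|^2).
\]
The first relation yields $\delta_{\rm aff}(u)\le Cd(u)$. By \eqref{eq-stab}, the second yields $\cR'(u)[u-v]\ge c_{n,s}d(u)^2$ for small $\varepsilon$. Since $\|u-v\|\le2d(u)$, we conclude that $\delta_{\rm aff}(u)\ge c\,d(u)$. \qed

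\section{Sharpness of the exponents in Theorems \ref{thm-stab} and \ref{thm-crit}}\label{sec-sharp}

Both estimates are two-sided, so it suffices to find normalized functions for which $d$ is positive and arbitrarily small. Let $0\ne\varphi\in C_{\rm c}^\infty(\R^n)$ and
\[
u_t:=\frac{U+t\varphi}{\|U+t\varphi\|_q}.
\]
For $t\ne0$ the function $u_t$ is not real analytic, so it does not belong to $\Ma$. Its deficit is positive by Theorem \ref{thm-main}, and hence $d(u_t)>0$ by \eqref{eq-stab}. On the other hand, $d(u_t)\to0$ and $\cE(u_t)^2\to S$ as $t\to0$. Therefore neither the power $2$ in the lower bound of Theorem \ref{thm-stab} nor the power $1$ in the lower bound of Theorem \ref{thm-crit} can be decreased.

\end{document}
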